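# Rich unit circles and an explicit power saving for unit distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $m$ points and $n$ unit circles in the plane have $O((mn)^{2/3-c}+m+n)$ incidences, for an explicit $c>0$ and all $m,n$. The main step shows that, for a fixed absolute $k$, only $O(m^{2-c})$ unit circles contain $k$ or more of $m$ given points.

## 1. Introduction

Let $u(n)$ be the maximum number of unit distances among $n$ points in the plane. Let $I(m,n)$ be the maximum number of incidences between $m$ points and $n$ unit circles.

**Previous results.** Spencer, Szemerédi and Trotter [SST] proved $u(n)=O(n^{4/3})$. More generally (see [Sz]),
$$I(m,n)=O\big((mn)^{2/3}+m+n\big).\tag{1}$$
Pach, Raz and Solymosi [PRS] showed that a rigidity conjecture would give $u(n)=O(n^{4/3}/\log^{1/12}n)$.

The best known upper bound is due to OpenAI [O]: $u(n)=O(n^\beta)$ for some $\beta<4/3$. Its proof rules out a sequence of counterexamples and gives no value of $\beta$. For $m\le n$, splitting the circles into groups of size $m$ turns it into an improvement of (1) only when $n<m^{5-3\beta}$. In the other direction, $u(n)>n^{1.014}$ for infinitely many $n$ [Sa].

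Erdős [Er] asked how many unit circles can contain at least three of $m$ points. The answer is conjectured to be $o(m^2)$, and Elekes [El] constructed $\Omega(m^{3/2})$. To my knowledge, no $o(m^2)$ bound was known even with three replaced by any other constant. For lines, the grid shows that no such bound holds.

**New results.** Put $c=\exp(-\exp(10^{16}))$.

**Theorem 1.** *For any $m$ points in the plane, the number of unit circles containing at least $1/c$ of them is $O(m^{2-c})$.*

**Theorem 2.** *For all $m,n$,*
$$I(m,n)=O\big((mn)^{2/3-c}+m+n\big).$$
*In particular, $u(n)=O(n^{4/3-2c})$.*

Thus the power saving of [O] becomes explicit and extends from $m=n$ to the whole range. It persists even when each circle contains only a bounded number of points. The constant $c$ is tiny, and I claim no numerical comparison with the unspecified $\beta$. The three-point question is not settled here, and the conjecture of [PRS] is neither used nor proved.

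**Method and credit.** The overall plan follows [O]:

- specialize to a number field, and treat bounded height separately;
- label points by rows and columns at every place, and apply the product formula to both kinds of two-edge paths;
- obtain rectangle products of small height;
- reach a contradiction from derivations and square classes, after excluding popular circles.

No result of [O] is assumed. That proof works in an expanding graph whose degrees tend to infinity, and neither property is available for Theorem 1. The new ingredients are a concentration lemma (§3), a Hilbert space argument that needs no expansion (§5), an effective algebraic step (§6), and a choice of height scale based on the rigidity of complete bipartite frameworks (§§6–7).

## 2. Preliminaries

We identify the plane with $\mathbb C$, and write $x^\pm=\max(\pm x,0)$.

### Heights

Let $K\subset\mathbb C$ be a number field closed under complex conjugation and containing the algebraic points under discussion. We write $\int\cdot\,d\nu$ for the sum over the places of $K$ with weights $[K_\nu:\mathbb Q_\nu]/[K:\mathbb Q]$. The archimedean places have total weight 1, and $1_\infty$ is their indicator.

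The product formula says that $\int\log|x|_\nu\,d\nu=0$ for $x\ne0$. The Weil height is
$$h(x)=\int\log^+|x|_\nu\,d\nu .$$
For $x\neq0$ it equals $\frac12\int\big|\log|x|_\nu\big|\,d\nu$, and $h(x)=h(1/x)=h(\bar x)$. Also $h(xy)\le h(x)+h(y)$ and $h(x+y)\le h(x)+h(y)+\log2$; see [BG].

In general $|\bar x|_\nu\ne|x|_\nu$. If $p,q$ are at unit distance, then $|p-q|_\nu|\bar p-\bar q|_\nu=1$ at every place.

A *step* is a field operation, or the extraction of a root of a nonzero polynomial of degree at most 3. A step applied to numbers of height at most $T$, where $T\ge1$, produces a number of height at most $5T$.

We use two forms of Bézout's inequality.

**(B1)** [He] If a variety in affine $n$-space is defined by polynomials of degree at most $d$, the degrees of its irreducible components sum to at most $d^n$. This sum does not increase on taking a linear section or the closure of a linear projection.

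**(B2)** Let $V\subset\overline{\mathbb Q}^{\,n}$, $n\ge4$, be defined by polynomials of degree at most 2 whose coefficients have heights summing to at most $T$. If a coordinate is constant on an irreducible component $V_0$ of $V$, its value has height at most $4^n(T+1)$.

When $V_0$ is a point, (B2) follows from the arithmetic Bézout inequality of [KPS, §2.2], which gives the bound $2^n(nT+2n\log(n+1))$. In general, choose coordinates forming a transcendence basis on $V_0$ and set them equal to roots of unity. Tuples of roots of unity are Zariski dense, so we can make the resulting fibre of $V_0$ finite, nonempty and disjoint from the other components. The new coefficients have height 0, so the case of a point applies.

### Systems

Fix a set $A$ of $m$ algebraic points and an integer $t\ge3$. A *system* is a set $B$ of centres, with $t$ distinct *marked points* $u_1(v),\dots,u_t(v)\in A$ at unit distance from each $v\in B$. For $i\ne j$, the pair $(u_i(v),u_j(v))$ determines $v$ up to two choices.

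A *subsystem* is a subset of $B$ with the same marks. A system is *$\gamma$-dense* if $|B|\ge m^{2-\gamma}$. It has *height at most $H$* if all its centres and marked points do.

Throughout, $\gamma>0$, and $m$ is sufficiently large in terms of $t$ and $\gamma$ only.

## 3. A concentration lemma

**Lemma 3.** *Let $B$ be $\gamma$-dense. Let $\varphi$ map its marked points to a real Hilbert space, with $\|\varphi(u)\|^2\le S$. Put $\Phi(v)=\frac1t\sum_i\varphi(u_i(v))$. Then there are a $4t^3\gamma$-dense subsystem and a vector $\Phi_0$ such that $\|\Phi(v)-\Phi_0\|^2\le 2S/t$ throughout the subsystem.*

*Proof.* We adapt the convergence proof for the perceptron algorithm [No]. Scale so that $S=1$, and start with $e(u)=\varphi(u)$. Suppose some vector $\theta$ with $\|\theta\|\le1$ satisfies $\langle e(u),\theta\rangle>1/t$ for more than $m^{1-2\gamma}$ points $u$. Replace $e(u)$ by $e(u)-\theta/t$ at those points, and repeat while possible.

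An update decreases $\|e(u)\|^2$ by at least $t^{-2}$. So each point is updated at most $t^2$ times, and there are at most $t^2m^{2\gamma}$ rounds. At the end, $\varphi-e$ therefore takes at most $(1+t^2m^{2\gamma})^{t^2}\le m^{3t^2\gamma}$ values.

Taking $\theta=e(u')$ in the stopping condition shows that at most $m^{2-2\gamma}$ pairs satisfy $\langle e(u),e(u')\rangle>1/t$. Discard the $o(|B|)$ centres having such a pair of distinct marked points. Every other centre satisfies $\|\frac1t\sum_ie(u_i(v))\|^2\le2/t$.

Finally, pigeonhole the $t$ values $(\varphi-e)(u_i(v))$. At least $\frac12m^{2-\gamma-3t^3\gamma}\ge m^{2-4t^3\gamma}$ centres remain. ∎

## 4. Dense systems have large height

**Proposition 4.** *If $4t^3\gamma\le1$ and a $\gamma$-dense system has height at most $H$, where $H\ge1$, then $t<e^{210H}$.*

*Proof.* Suppose $t\ge e^{210H}$. Let $\sigma:K\to\mathbb C$ be a uniformly random embedding. Call $p$ *inside* if $|\sigma p|,|\sigma\bar p|\le e^{8H}$. By Markov's inequality, a point of height at most $H$ is inside with probability at least $3/4$.

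Tile $\mathbb C^2=\mathbb R^4$ by cubes of side $e^{-40H}$. For inside points, $(\sigma p,\sigma\bar p)$ lies in one of $N\le256e^{192H}$ cubes. Define $\varphi(p)$, as an $L^2$ function of $\sigma$, to be the basis vector of $\mathbb R^N$ indexed by that cube, or $0$ if $p$ is not inside. Lemma 3 gives distinct centres $v,v'$ with $\|\Phi(v)-\Phi(v')\|^2\le8/t$.

Call a marked point of $v$ *matched* if it is inside and shares its cube with an inside marked point of $v'$. By Cauchy–Schwarz, a random marked point of $v$ is inside but unmatched with probability at most $\sqrt{8N/t}\le1/8$. It is therefore matched with probability at least $5/8$.

At most two marked points of $v$ lie on the unit circle about $v'$. Hence some marked point $u$ off that circle is matched with probability at least $1/2$. The number
$$f=(u-v')(\bar u-\bar v')-1$$
is nonzero, and $h(f)\le4H+3\log2\le7H$.

With probability at least $1/4$, the point $u$ is matched to some $u'$ and $v'$ is inside. Since $(u'-v')(\bar u'-\bar v')=1$, we then have $|\sigma f|\le6e^{-32H}$. So $h(f)=h(1/f)\ge(32H-\log6)/4>7H$, a contradiction. ∎

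## 5. Logarithms of edge vectors are almost additive

A *random edge* $(u,v)$ of a system consists of a uniformly random centre $v$ and a uniformly random marked point $u$ of $v$.

**Proposition 5.** *Let $0<\varepsilon\le10^{-2}$, $t\ge\varepsilon^{-16}$, $H\ge\varepsilon^{-8}$ and $16t^6\gamma\le1$. Every $\gamma$-dense system of height at most $H$ has a $16t^6\gamma$-dense subsystem with the following property. There are real functions $\alpha_u,\beta_v$ on the places, one for each marked point and each centre, such that a random edge satisfies*
$$\mathbb E\int\big|\log|u-v|_\nu-\alpha_u(\nu)-\beta_v(\nu)\big|\,d\nu\le40\varepsilon H .$$

*Proof.* We often omit the subscript $\nu$.

**Step 1: outside a window.** Let $x_p(\nu,r)$ be the indicator of $-\log^+|\bar p|_\nu<r<\log^+|p|_\nu$. For a centre or marked point $p$, its integral against $d\nu\,dr$ is $2h(p)\le2H$.

Put $f_v=\frac1t\sum_ix_{u_i(v)}$. Apply Lemma 3 in $L^2(d\nu\,dr)$, pass to the resulting subsystem, and fix a centre $v_0$ in it. Every remaining centre satisfies $\|f_v-f_{v_0}\|^2\le16H/t$. Define
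$$D=D_\nu=\frac1\varepsilon\int f_{v_0}(\nu,r)\,dr,\qquad J=\{(\nu,r):|r|\le D_\nu\},\qquad L=\frac{4H}\varepsilon .$$
The window $J$ has measure at most $L$. By Markov's inequality, $f_{v_0}\le\varepsilon$ outside $J$.

For an edge $(u,v)$, put $\xi=\log|u-v|=-\log|\bar u-\bar v|$. Let
$$\xi_0=\xi-(\xi-D)^++(-\xi-D)^+$$
be its truncation to $[-D,D]$. For any point $p$, set
$$\alpha_p=(\log|p|-D)^+-(\log|\bar p|-D)^+ .$$

Each of the three numbers $(\log|u|-D)^+$, $(\log|v|-D)^+$, $(\xi-D)^+$ is at most the sum of the other two plus $1_\infty$. So the third differs from the sum of the first two by at most twice their minimum plus $1_\infty$. Applying this also to the conjugates gives
$$|\xi-\xi_0-\alpha_u-\alpha_v|\le2\int_{|r|>D}x_ux_v\,dr+2\cdot1_\infty .$$
By Cauchy–Schwarz, $\int_{J^c}f_vx_v\le2\varepsilon H+H\sqrt{32/t}$. Thus, for every remaining $v$,
$$\mathbb E\Big[\int|\xi-\xi_0-\alpha_u-\alpha_v|\,d\nu\ \Big|\ v\Big]\le5\varepsilon H.\tag2$$
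It remains to show that, on a further subsystem, $\xi_0$ is nearly a function of $v$.

**Step 2: rows and columns.** At a nonarchimedean place, the *cells of size $\rho$* are the closed balls of radius $\rho$. At an archimedean place, they are the squares of a grid of side $\rho$ in the corresponding copy of $\mathbb C$, shifted by $\rho\zeta$, where $\zeta\in[0,1]^2$.

A *test* is a triple $(\nu,r,\zeta)$. Integrals without a differential are over tests, with measure $d\nu\,dr\,d\zeta$. At a given test, the *row* of $p$ is the cell of size $e^r$ containing $p$. Its *column* is the cell of size $e^{-r}$ containing $\bar p$.

Let $Z(p,q)$ and $W(p,q)$ indicate that $p,q$ have the same row and the same column, respectively. Their idealized versions are
$$Z^*(p,q)=1[\log|p-q|\le r],\qquad W^*(p,q)=1[r\le-\log|\bar p-\bar q|].$$
A shifted grid of side $\rho$ separates two points at distance $d$ with probability at most $\sqrt2d/\rho$, and always separates them if $d>\sqrt2\rho$. Since $\sqrt2+\log\sqrt2<2$, every pair satisfies
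$$\int|Z-Z^*|\le2,\qquad\int|W-W^*|\le2.\tag3$$

Using orthonormal vectors $e_\bullet$ indexed by cells, define a vector-valued $L^2$ function of the test by
$$\varphi(p)=\Big(1_{r\ge-D}\,(e_{\mathrm{row}(p)}-e_{\mathrm{row}(0)}),\ \ 1_{r\le D}\,(e_{\mathrm{col}(p)}-e_{\mathrm{col}(0)})\Big).$$
By (3), all centres and marked points satisfy $\|\varphi(p)\|^2\le4(H+L/2+2)\le3L$. Apply Lemma 3 again. We obtain a $16t^6\gamma$-dense subsystem $B$, so $|B|\ge m$. From now on $(u,v)$ is a random edge of $B$, and
$$\mathbb E\,\big\|\mathbb E[\varphi(u)\mid v]-\mathbb E\varphi(u)\big\|^2\le6L/t.\tag4$$

**Step 3: an inequality for two-edge paths.** At each place let $r_0$ be uniform in $[-D,D]$, with $r_0=0$ if $D=0$. Put $\omega(\nu,r)=\Pr(r_0\le r)$. Obtain $\chi(p)$ by multiplying the two components of $\varphi(p)$ by $\sqrt\omega$ and $\sqrt{1-\omega}$. This operation is a linear contraction. Let
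$$\ell(p,q)=\tfrac12\|\chi(p)-\chi(q)\|^2=\int\big(\omega(1-Z)+(1-\omega)(1-W)\big).$$
By (3), this differs by at most 4 from
$$\ell^*(p,q)=\int\mathbb E_{r_0}\big[(\log|p-q|-r_0)^++(\log|\bar p-\bar q|+r_0)^+\big]\,d\nu .$$
Put $Q(p,q)=\int_JZ^*(p,q)W^*(p,q)$. We claim that if $p\ne p'$ are both at unit distance from $o$, then
$$\ell(p,p')\ge\frac{\ell(p,o)+\ell(p',o)}2+\frac{Q(p,p')^2}{4L}-9.\tag5$$

To prove this, write
$$\begin{aligned}a&=\log|p-p'|-r_0,& b&=\log|\bar p-\bar p'|+r_0,\\ y&=\log|p-o|-r_0,& y'&=\log|p'-o|-r_0 .\end{aligned}$$
The identity $\bar p-\bar p'=-(p-p')/((p-o)(p'-o))$ gives $a-b=y+y'$. Therefore
$$|a|+|b|=|y+y'|+2\min(a^+,b^+)+2\min(a^-,b^-).$$
We deduce that
$$|a|+|b|\ge|y|+|y'|+2\min(a^-,b^-)-2\cdot1_\infty.\tag6$$
This is immediate if $yy'\ge0$. Otherwise, say $y>0>y'$, and put $k=\min(y,-y')$, so that $|y|+|y'|=|y+y'|+2k$. We need $\min(a^+,b^+)\ge k-1_\infty$. At a nonarchimedean place, $a=y$ and $b=-y'$. At an archimedean place we may assume $k\ge1$, and then the triangle inequality gives $a\ge y-1$ and $b\ge-y'-1$. This proves (6).

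The product formula gives $\int(a+b)\,d\nu=0$. Hence
$$\ell^*(p,p')=\tfrac12\int\mathbb E_{r_0}(|a|+|b|)\,d\nu .$$
Also $\ell^*(p,o)=\int\mathbb E_{r_0}|y|\,d\nu$, and similarly for $p'$.

Next, $\min(a^-,b^-)$ is the distance from $r_0$ to the complement of the interval $\{r:Z^*(p,p')W^*(p,p')=1\}$. If this interval meets $[-D,D]$ in length $j_\nu$, Cauchy–Schwarz gives
$$\int\mathbb E_{r_0}\min(a^-,b^-)\,d\nu\ge\int_{D>0}\frac{j_\nu^2}{8D}\,d\nu\ge\frac{Q(p,p')^2}{4L}.$$
Integrating (6) proves (5) for $\ell^*$ with error 1. Replacing $\ell^*$ by $\ell$ costs at most 8.

**Step 4: centres rarely share both a row and a column.** Let $u'$ be a conditionally independent copy of $u$ given $v$. Let $v'$ be a conditionally independent copy of $v$ given $u$. Then $\Pr(u'=u)=1/t$ and $\Pr(v'=v)\le m/(t|B|)\le1/t$.

When $p=p'$, inequality (5) fails by at most $7L$, because $\ell\le6L$ and $Q\le L$. Adding (5) for the paths $u,v,u'$ and $v,u,v'$ therefore gives
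$$\frac{\mathbb E\,Q(v,v')^2}{4L}\le\mathbb E\ell(u,u')+\mathbb E\ell(v,v')-2\mathbb E\ell(u,v)+18+\frac{14L}t .$$

Put $U=\chi(u)$ and $V=\chi(v)$. Then $\mathbb E\ell(u,u')\le\operatorname{Var}U$ and $\mathbb E\ell(v,v')\le\operatorname{Var}V$, while
$$2\mathbb E\ell(u,v)=\mathbb E\|U-V\|^2\ge\operatorname{Var}U+\operatorname{Var}V-2\operatorname{Cov}(U,V).$$
By (4),
$$\operatorname{Cov}(U,V)=\mathbb E\big\langle\mathbb E[U\mid v]-\mathbb EU,\,V\big\rangle\le L\sqrt{18/t}.$$
Since $t\ge\varepsilon^{-16}$ and $L\ge4\varepsilon^{-9}$, we get $\mathbb E\,Q(v,v')^2\le36\varepsilon^8L^2$. Using (3),
$$\int_J\mathbb E\,[Z(v,v')W(v,v')]\le6\varepsilon^4L+4\le9\varepsilon^4L.\tag7$$

**Step 5: inside the window.** Fix a test in $J$, and let $\mu$ be the law of $u$. Put $a_v=\mu(\mathrm{row}(v))$ and $b_v=\mu(\mathrm{col}(v))$. Let $\pi_{ij}$ be the probability that $v$ has row $i$ and column $j$. Cauchy–Schwarz, followed by Jensen's inequality for conditioning on $u$, gives
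$$\mathbb E\,a_vb_v=\sum_{i,j}\pi_{ij}\,\mu(i)\mu(j)\le\Big(\sum_{i,j}\pi_{ij}^2\Big)^{1/2}\le\big(\mathbb E\,[Z(v,v')W(v,v')]\big)^{1/2}.$$
By (7) and Cauchy–Schwarz, $\int_J\mathbb E\,a_vb_v\le3\varepsilon^2L$.

The differences $\mathbb E[Z(u,v)\mid v]-a_v$ and $\mathbb E[W(u,v)\mid v]-b_v$ are two coordinates of the vector in (4) at this test. Also $Z^*(u,v)+W^*(u,v)=1$ almost everywhere. Writing $p_v=\mathbb E[Z^*(u,v)\mid v]$, we obtain from (3) and (4) that
$$\int_J\mathbb E\,p_v(1-p_v)\le3\varepsilon^2L+L\sqrt{12/t}+4\le4\varepsilon^2L=16\varepsilon H.$$
Finally, $\xi_0=D-\int_{-D}^DZ^*(u,v)\,dr$. Hence
$$\mathbb E\int\big|\xi_0-\mathbb E[\xi_0\mid v]\big|\,d\nu\le\int_J\mathbb E\,|Z^*(u,v)-p_v|=2\int_J\mathbb E\,p_v(1-p_v)\le32\varepsilon H.$$
Together with (2), this proves the proposition with $\beta_v=\alpha_v+\mathbb E[\xi_0\mid v]$. ∎

## 6. Two facts about complete bipartite patterns

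Fix $M=10^{13}$ and $C=2^{20M}$. A *pattern* consists of disjoint $M$-element sets $X,Y$ of algebraic points and, for each $a\in X$ and $x\in Y$, a centre $v_{ax}$ at unit distance from both. We require:

- **(P1)** No unit circle contains a point of $X$ and two points of $Y$.
- **(P2)** There are no two perpendicular lines containing $X$ and $Y$ respectively.

Put $R_{ax}=(a-v_{ax})/(x-v_{ax})$. The squared distance between $a$ and $x$ is then
$$d(a,x)=2-R_{ax}-R_{ax}^{-1}.\tag8$$
The *rectangle ratios* of the pattern are the numbers $R_{ax}R_{a'x'}/(R_{ax'}R_{a'x})$.

**Proposition 6.** *If all rectangle ratios of a pattern have height at most $T$, where $T\ge1$, then some $R_{ax}$ has height at most $CT$.*

*Proof.* Fixing one point of $X$ and one of $Y$, write $R_{ax}=\kappa_{ax}f_af_x$, where each $\kappa_{ax}$ is a rectangle ratio. Treat the $\kappa_{ax}$ as constants. In the $8M$ variables $z_p,w_p,f_p,g_p$, for $p\in X\cup Y$, consider the equations
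$$f_pg_p=1,\qquad(z_a-z_x)(w_a-w_x)=2-\kappa_{ax}f_af_x-\kappa_{ax}^{-1}g_ag_x .$$
The pattern gives a solution with $(z_p,w_p)=(p,\bar p)$. Let $V_0$ be an irreducible component containing it.

Suppose some function $R_{ax}=\kappa_{ax}f_af_x$ is constant on $V_0$. Adjoin it as a coordinate. By (B2), its height is at most $4^{8M+1}(4M^2T+1)\le CT$, as required. So assume that none is constant. We derive a contradiction.

*Nondegeneracy.* Work in the function field $F=\overline{\mathbb Q}(V_0)$. A polynomial that is nonzero at the pattern is nonzero in $F$. So the $z_p$ are distinct, and so are the $w_p$.

Three points on a curve $(z-z_0)(w-w_0)=1$ satisfy
$$d_{12}d_{13}d_{23}+\det(1,z_i,w_i)^2=0,\qquad d_{ij}=(z_i-z_j)(w_i-w_j).$$
For three distinct points of the real plane, this equation says that the circumradius is 1. Hence (P1) persists over $\overline F$.

*Differentiation.* The derivations of $F/\overline{\mathbb Q}$ that kill a given nonconstant element form a proper subspace. So there is a derivation $\partial$ with $\partial R_{ax}\ne0$ for all $a,x$. Put $\theta_p=\partial f_p/f_p$. Then $\theta_a+\theta_x=\partial R_{ax}/R_{ax}\ne0$.

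For $a\in X$, define polynomials in $z,w$ by
$$d_a=(z-z_a)(w-w_a),\qquad q_a=d_a(d_a-4).$$
For $x\in Y$ we have $q_a(z_x,w_x)=(R_{ax}-R_{ax}^{-1})^2\ne0$. Differentiate the defining equations and square. This shows that the $M$ points $(z_x,w_x,\partial z_x,\partial w_x,\theta_x)\in\overline F^{\,5}$ satisfy all the equations
$$\big((\dot z-\partial z_a)(w-w_a)+(z-z_a)(\dot w-\partial w_a)\big)^2=(\theta+\theta_a)^2q_a(z,w)\qquad(a\in X)$$
in the variables $(z,w,\dot z,\dot w,\theta)$.

These equations have degree 6. Put $N=6^5$. By (B1), some irreducible component $S$ of their zero set, of degree at most $N$, contains the points belonging to two distinct $x,x'\in Y$. Neither $\theta+\theta_a$ nor $q_a$ vanishes identically on $S$. So every $q_a$ is a nonzero square in $\overline F(S)$.

*Square classes.* Let $\Gamma$ be the closure of the projection of $S$ to the $(z,w)$-plane. Both $z$ and $w$ are nonconstant on $\Gamma$.

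Suppose the $q_a$ generate a group of $2^k$ square classes in $\overline F(\Gamma)$. Their square roots give a dominant rational map from $S$ to an irreducible cover of $\Gamma$ of degree $2^k$. A general fibre of $S\to\Gamma$ therefore has at least $2^k$ components. It is a linear section of $S$, so $2^k\le N$ by (B1).

Since $M>7N^3$, there is $X'\subset X$ with $|X'|>7N^2$ on which the square class of $q_a$ is constant. Fix $b\in X'$. Then $q_aq_b$ is a square in $\overline F(\Gamma)$ for all $a\in X'$.

If $\Gamma$ is the whole plane, this is impossible: for $a\ne b$, the factor $z-z_a$ divides $q_aq_b$ exactly once.

So $\Gamma$ is a curve $G=0$, where $G$ is irreducible, has degree at most $N$, and involves both variables. Let $E$ be the set of zeros of $G_zG_wq_b$ on $\Gamma$. Then $|E|\le N(2N+2)$.

Discard $a\in X'$ if $z_a$ is the $z$-coordinate of a point of $E$, or a root of the leading coefficient of $G$ as a polynomial in $w$. Do the same with $z$ and $w$ interchanged. At most $2|E|+2N$ elements are discarded, so more than $|E|$ remain.

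For a remaining $a$, the line $z=z_a$ meets $\Gamma$ transversally in $\deg_wG$ distinct smooth points outside $E$. At any such point with $w\ne w_a$, the square $q_aq_b$ would have a simple zero. Hence $\deg_wG=1$ and $(z_a,w_a)\in\Gamma$. By symmetry, $\deg_zG=1$. There are two cases.

- **$\Gamma$ is a line** $w=\lambda z+\lambda'$ with $\lambda\ne0$. Then $d_a=\lambda(z-z_a)^2$ on $\Gamma$. So $q_a$ has a simple zero at $z=z_a+2/\sqrt\lambda$.
- **$\Gamma$ is a conic** $(z-z_0)(w-w_0)=\rho$ with $\rho\ne0$. It contains the points belonging to $a,x,x'$, so $\rho\ne1$ by (P1). With $s=(z-z_0)/(z_a-z_0)$, we have $d_a=\rho(2-s-1/s)$. Since $\rho\ne1$, the equation $d_a=4$ has a simple root $s_0\ne0$, independent of $a$. So $q_a$ has a simple zero at $z=z_0+s_0(z_a-z_0)$.

In both cases this zero must also be a zero of $q_b$, so it lies in $E$. Distinct $a$ give distinct zeros, and more than $|E|$ elements remain. This is a contradiction. ∎

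The second fact expresses the rigidity of complete bipartite frameworks. Condition (P2) excludes Dixon's classical flexible example.

**Lemma 7.** *Suppose all $R_{ax}$ in a pattern have height at most $T$, where $T\ge1$. Rotate and translate the plane so that one chosen point of $X$ is $0$ and another is positive real. Then every $v_{ax}$ has height at most $5^{10^5}T$.*

*Proof.* We compute $v_{ax}$ from the numbers $R_{ax}$ by steps in the sense of §2. Equation (8) gives all $d(a,x)$. We first compute the squared distance between some two points on the same side. Note that $p\mapsto d(p,x)-d(p,x')$ is affine, with gradient $2(x'-x)$.

*Case 1: one side contains three points on a line, and the other side does not lie in a line perpendicular to it.* Say the three points are $a_0$, $a_1$ and $a_2=(1-\lambda)a_0+\lambda a_1$, in $X$. Some function $d(\cdot,x)-d(\cdot,x')$ with $x,x'\in Y$ is nonconstant on their line, and its three values determine $\lambda$. We then obtain $d(a_0,a_1)$ from
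$$d(a_2,x)=(1-\lambda)d(a_0,x)+\lambda d(a_1,x)-\lambda(1-\lambda)d(a_0,a_1).$$

*Case 2: otherwise.* By (P2), $Y$ is not collinear. Hence $X$ has no three collinear points. Choose noncollinear $x_0,x_1,x_2\in Y$. The functions $d(\cdot,x_i)-d(\cdot,x_0)$, for $i=1,2$, are affine coordinates whose values on $X$ are known.

In these coordinates $d(\cdot,x_0)$ is a quadratic polynomial $q$. It is a sum of two squares of affine functions, so its symmetric $3\times3$ matrix is singular. Five points of $X$ impose independent conditions on quadratics and lie on a unique conic $q_1=0$, which is nonsingular. Linear interpolation at these points computes $q_0$ and $q_1$ with $q=q_0+\lambda q_1$ for some $\lambda$.

This $\lambda$ is a root of the cubic $\det(q_0+\lambda q_1)$, whose leading coefficient is nonzero. So we obtain $q$. Its quadratic part gives the squared distances within $X$.

In either case, place the two points at known distance on the real axis, one of them at $0$. Each point of the other side is an intersection of two known circles with distinct centres, so its coordinates are found by solving a quadratic. The same then applies to each point of the first side, and to $v_{ax}$. Finally, change to the coordinates in the statement. For any one centre, the whole computation takes far fewer than $10^5$ steps. ∎

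## 7. Proof of Theorem 1

Set
$$\varepsilon=C^{-3},\qquad t=\lceil\exp(C^{25})\rceil,\qquad\delta=t^{-7}.$$
Since $C^{25}<\exp(4\cdot10^{15})$, we have $4t\le1/c$ and $54c\le\delta$. It therefore suffices to prove:

> **(∗)** For large $m$, fewer than $2m^{2-\delta}$ unit circles contain at least $4t$ points of an $m$-point set $A$.

Suppose this fails. The incidences, and the distinctness of the points and of the centres, are polynomial conditions over $\mathbb Q$. By Tarski's transfer principle, we may assume that all coordinates are real algebraic.

**Step 1: cleaning.** Call a line or unit circle *heavy* if it contains at least $m^{2/3}$ points of $A$. Any $k$ heavy curves cover at least $km^{2/3}-k^2$ points. Taking $k=\lceil2m^{1/3}\rceil$ shows that there are $O(m^{1/3})$ heavy curves. So $O(m^{2/3})$ points of $A$ lie on two of them.

From our circles, discard the heavy ones and the $O(m^{5/3})$ that pass through such points. On each remaining circle, choose $2t$ points with no two on a common heavy curve. Among these, mark $t$ points whose heavy lines, where they exist, have directions all in $[0,\pi/2)$ or all in $[\pi/2,\pi)$.

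This gives a $\delta$-dense system $B_0$. No two marked points of one centre lie on a common heavy circle or on perpendicular heavy lines.

**Claim.** *Let $B\subset B_0$ be $\gamma$-dense with $M^2\gamma<1/3$, and let $i\ne j$. For each pair of the form $(u_i(v),u_j(v))$ with $v\in B$, fix one such centre. These pairs and centres form at least $m^{2M-2M^2\gamma}$ patterns with ordered sides.*

The pairs have density at least $m^{-\gamma}/2$ in $A\times A$. Two applications of Hölder's inequality give at least $2^{-M^2}m^{2M-M^2\gamma}$ tuples $(a_1,\dots,a_M;x_1,\dots,x_M)$ in which every $(a_k,x_l)$ is such a pair. Only $O(m^{2M-1/3})$ tuples have a repeated point, or three points on a line or unit circle that is not heavy. All the others satisfy (P1) and (P2), by the cleaning. This proves the claim.

**Step 2: choosing coordinates.** Put
$$R_{ij}(v)=\frac{u_i(v)-v}{u_j(v)-v},\qquad\tau(v)=1+\min_{i\ne j}h(R_{ij}(v)).$$
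These quantities are invariant under rotations and translations. Relabel the marks of each centre so that the minimum is attained at $(i,j)=(1,2)$, and apply the claim to $B_0$ with these indices.

In each pattern, select a pair $(a_k,x_l)$ whose centre $v$ has the largest $\tau(v)$. Use the first two points of $X\setminus\{a_k\}$ to fix coordinates as in Lemma 7. In these coordinates,
$$h(v)\le5^{10^5}\tau(v).\tag9$$
Pigeonhole $(k,l)$ and the other $2M-2$ points. This gives one choice of coordinates in which (9) holds for a set $B_1$ of at least $M^{-2}m^{2-2M^2\delta}$ centres. We use these coordinates from now on. All points remain algebraic.

For each marked point $u$, discard one centre with the least $\tau$ among the centres of $B_1$ that mark $u$. At most $m$ centres are lost. Call the remaining system $B_2$.

A marked point $u$ of $v\in B_2$ also lies on the unit circle about another $v'\in B_1$ with $\tau(v')\le\tau(v)$. It can be computed from $v,v'$ and their conjugates in fewer than 100 steps. Therefore
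$$h(v)\le C\tau(v),\qquad1+h(u)\le C\tau(v).\tag{10}$$
Conversely, (8) computes $R_{ij}(v)$ from $u_i(v),u_j(v)$ and their conjugates in a few steps. So at most one marked point of $v$ has $1+h(u)<\tau(v)/C$.

**Step 3: choosing a scale.** For $k\ge0$, let
$$B^{(k)}=\{v\in B_2:2^k\le\tau(v)<2^{k+1}\},\qquad A^{(k)}=\{u\in A:2^k/C\le1+h(u)\le2^{k+1}C\}.$$
Each centre in $B^{(k)}$ marks at least two points of $A^{(k)}$, so $|B^{(k)}|\le|A^{(k)}|^2$. Also $\sum_k|A^{(k)}|=O(m)$. Hence
$$|B_2|=\sum_k|B^{(k)}|\le O(m)\max_k|B^{(k)}|^{1/2}.$$
So some $B^{(k)}$ is $\gamma$-dense, with $\gamma=5M^2\delta$. Put $H=2^{k+1}C$. By (10), this system has height at most $H$. All its centres satisfy
$$h(R_{ij}(v))\ge\frac H{2C}-1\qquad(i\ne j).\tag{11}$$

**Step 4: the contradiction.** We have $17t^6\gamma M^2=85M^4/t<1/3$, so all the density hypotheses below hold. Proposition 4 gives $H>C^{25}/210\ge\varepsilon^{-8}$. Also $t\ge\varepsilon^{-16}$. Pass to the subsystem given by Proposition 5.

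Choose the two indices $i\ne j$ for which the edges $(u_i(v),v)$ and $(u_j(v),v)$ have the smallest mean errors in that proposition. These two means sum to at most $80\varepsilon H$. By Markov's inequality, at least half of the centres satisfy
$$\int\big|\log|R_{ij}(v)|_\nu-\alpha_{u_i(v)}(\nu)+\alpha_{u_j(v)}(\nu)\big|\,d\nu\le160\varepsilon H .$$
They form a $17t^6\gamma$-dense system, so the claim provides a pattern for the indices $i,j$.

In each rectangle ratio of this pattern, the functions $\alpha$ cancel. Each ratio therefore has height at most $\frac12\cdot4\cdot160\varepsilon H=320\varepsilon H$. By Proposition 6, some centre satisfies
$$h(R_{ij}(v))\le320C\varepsilon H=320H/C^2 .$$
This contradicts (11), proving (∗) and Theorem 1. ∎

## 8. Proof of Theorem 2

Put $\eta=\delta/2\ge27c$. Two points lie on at most two unit circles. By Cauchy–Schwarz, $m$ points and $n'$ unit circles therefore have $O(n'+m\sqrt{n'})$ incidences.

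By (∗), only $O(m^{2-\delta})$ circles contain at least $4t$ points. Apply the preceding bound to those circles. Every other circle contributes $O(1)$ incidences, so
$$I(m,n)=O(n+m^{2-\eta}).\tag{12}$$

Exchanging points and centres shows that $I(m,n)=I(n,m)$, so assume $m\le n$. If $n\ge m^2$, then (12) suffices. Otherwise, put
$$r=\lceil m^{2/3-3c}n^{-1/3}\rceil\le2m^{1/3}.$$
The polynomial partitioning theorem [GK] gives a nonzero polynomial $f$ of degree $O(r)$ such that the complement of its zero set has $O(r^2)$ components, each containing $O(m/r^2)$ of the points.

At most $O(r)$ circles are contained in $\{f=0\}$, and they contribute $O(m+r^2)=O(m)$ incidences. Every other circle meets $\{f=0\}$ in $O(r)$ points and enters $O(r)$ components. Applying (12) in each component gives
$$I(m,n)=O\big(nr+r^2(m/r^2)^{2-\eta}\big).$$
Since $m/r^2\ge m^{1/3}/4$, this is
$$O\big(n+m^{2/3-3c}n^{2/3}+m^{2/3+6c-\eta/3}n^{2/3}\big)=O\big(n+m^{2/3-3c}n^{2/3}\big).$$
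Finally, $n\le m^2$ gives $m^{-3c}\le(mn)^{-c}$. The bound on unit distances follows from $u(n)\le I(n,n)$. ∎

## References

- [BG] E. Bombieri and W. Gubler, *Heights in Diophantine Geometry*, Cambridge University Press, 2006.
- [El] G. Elekes, $n$ points in the plane can determine $n^{3/2}$ unit circles, *Combinatorica* 4 (1984), 131.
- [Er] P. Erdős, Some problems on elementary geometry, *Austral. Math. Soc. Gaz.* 2 (1975), 2–3.
- [GK] L. Guth and N. H. Katz, On the Erdős distinct distances problem in the plane, *Ann. of Math.* 181 (2015), 155–190.
- [He] J. Heintz, Definability and fast quantifier elimination in algebraically closed fields, *Theoret. Comput. Sci.* 24 (1983), 239–277.
- [KPS] T. Krick, L. M. Pardo and M. Sombra, Sharp estimates for the arithmetic Nullstellensatz, *Duke Math. J.* 109 (2001), 521–598.
- [No] A. Novikoff, On convergence proofs on perceptrons, *Proc. Sympos. Math. Theory of Automata* (1962), 615–622.
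- [O] OpenAI, A power saving for planar unit distances, preprint, 23 September 2026, github.com/openai/math.
- [PRS] J. Pach, O. E. Raz and J. Solymosi, Erdős's unit distance problem and rigidity, *SoCG 2026*; arXiv:2507.15679.
- [Sa] W. Sawin, An explicit lower bound for the unit distance problem, arXiv:2605.20579.
- [SST] J. Spencer, E. Szemerédi and W. T. Trotter, Unit distances in the Euclidean plane, in *Graph Theory and Combinatorics*, Academic Press, 1984.
- [Sz] L. Székely, Crossing numbers and hard Erdős problems in discrete geometry, *Combin. Probab. Comput.* 6 (1997), 353–358.
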